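\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\mass}{\mathfrak{m}}

\title[Admissible metrics on four-manifolds]{Existence of admissible metrics on simply connected four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21; Secondary 53C18, 53C25, 58E20}

\begin{document}

\begin{abstract}
We determine, up to homeomorphism, the closed simply connected four-manifolds that carry a metric with Schouten tensor in the cone $\Gamma_2$. The only obstructions are positive scalar curvature and the strict Hitchin--Thorpe inequality. In particular, $k\CP\#l\CPb$ carries such a metric if and only if $l\le 5k+3$ and $k\le 5l+3$.
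\end{abstract}

\maketitle

\section{Introduction}

Let $(M^4,g)$ be a closed Riemannian four-manifold with scalar curvature $S$ and Schouten tensor $A=\frac12\big(\Ric-\frac S6g\big)$. We call $g$ \emph{admissible} if $\lambda(A)\in\Gamma_2$, that is,
\begin{equation}\label{adm}
S>0\quad\text{and}\quad\sigma_2(A)=\tfrac1{24}\big(S^2-3|\Ric|^2\big)>0\quad\text{on }M.
\end{equation}
We study which manifolds carry such a metric.

Condition \eqref{adm} is the standing hypothesis of fully nonlinear conformal geometry in dimension four. Gursky and Streets \cite{GS} put a Riemannian structure on the set of admissible metrics $e^{-2u}g$ in a conformal class. Its geodesic equation is
\begin{equation}\label{GSeq}
u_{tt}\,\sigma_2(A_u)-\sigma_2^{ij}(A_u)\,u_{ti}u_{tj}=0,\qquad A_u=A+\nabla^2u+du\otimes du-\tfrac12|\nabla u|^2g .
\end{equation}
They used it to prove uniqueness for the $\sigma_2$-Yamabe problem. He \cite{He} and He, Xu and Zhang \cite{HXZ} proved $C^{1,1}$ regularity for \eqref{GSeq}, and Huang, Sui and Xie \cite{HSX} solved a wider class of such equations. All these results assume that an admissible metric is given.

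Within one conformal class, existence was settled by Chang, Gursky and Yang \cite{CGY1}: the class $[g]$ contains an admissible metric if and only if
\begin{equation}\label{classA}
Y(M,[g])>0\quad\text{and}\quad\int_M\sigma_2(A)\,dV>0,
\end{equation}
where $Y$ is the Yamabe constant. The remaining question is topological. An admissible metric has $0<\Ric<\frac S2g$, so $\pi_1(M)$ is finite, and the basic case is the simply connected one. With the operator norm for the Weyl tensor,
\begin{equation}\label{GB}
8\pi^2\chi=\int_M\big(|W|^2+4\sigma_2\big),\qquad 4\pi^2(2\chi\pm3\tau)=\int_M\big(2|W^\pm|^2+4\sigma_2\big).
\end{equation}
So $M$ satisfies the strict Hitchin--Thorpe inequality $2\chi>3|\tau|$. For $k\CP\#l\CPb$ this reads
\begin{equation}\label{HT}
l\le5k+3\quad\text{and}\quad k\le5l+3 .
\end{equation}

In her 2018 ICM lecture, Chang \cite[\S2d]{Chang} proposed the program of finding all four-manifolds on which \eqref{classA} can hold. The examples listed there form a finite set: $S^4$, $2\CP$ and the del Pezzo surfaces. Since positive Einstein metrics are admissible, infinitely many more follow from recent work. Ozuch \cite{Oz}, Chu and Stern \cite{CS}, and Broder and Lafuente \cite{BL} found positive Einstein metrics on $\#_k(S^2\times S^2)$. Ozuch also treated $k\CP\#(2k+1)\CPb$, where $|\tau|=\chi/3$, and Li and Sun \cite{LS2} obtained further toric families. These metrics are torus invariant in \cite{Oz,BL,LS2}, and Broder and Lafuente show that torus-invariant Einstein metrics obey an improved Hitchin--Thorpe inequality. We prove that no improvement holds for admissible metrics.

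\begin{thm}\label{main}
The manifold $k\CP\#l\CPb$, with its standard smooth structure, carries an admissible metric if and only if \eqref{HT} holds. Every $\#_k(S^2\times S^2)$ carries one.
\end{thm}

The second assertion follows from the papers just cited, and our construction reproves it. The first completes the list in the simply connected case.

\begin{thm}\label{homeo}
A closed simply connected smooth four-manifold is homeomorphic to a manifold with an admissible metric if and only if it is homeomorphic to a manifold of positive scalar curvature and $2\chi>3|\tau|$.
\end{thm}

\begin{cor}\label{cor}
Let $M$ be $\#_k(S^2\times S^2)$, or $k\CP\#l\CPb$ subject to \eqref{HT}.
\begin{enumerate}
\item $M$ carries an admissible metric with $\sigma_2(A)\equiv1$.
\item The infimum of $\int_M|\Ric|^2dV$ over all metrics on $M$ is zero.
\item If $l=5k+3$, then $M$ carries a metric with $0<\Ric<\frac S2g$ and $\int_M|W^+|^2dV<2\pi^2$, although $b^+(M)=k$ is arbitrary.
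\end{enumerate}
\end{cor}

Our metrics are not Einstein, and we do not address exotic smooth structures or the classification of finite quotients.

Connected sums cannot give Theorem \ref{main}, because each summand lowers $\int\sigma_2$ by a definite amount. We use Ricci-flat pieces instead, which cost nothing. They are toric orbifolds, described by the following data.

\begin{defn}\label{stable}
A \emph{chain} is a sequence $v_0,\dots,v_{n+1}$ in $\R^2$, $n\ge1$, with $v_0=(1,0)$ and $v_{n+1}=\pm v_0$. Write $v_m=(a_m,c_m)$. The chain is \emph{stable} if:
\begin{enumerate}
\item[(S1)] $v_0,\dots,v_n$ are pairwise linearly independent, and $0<|a_m|<1$ for $1\le m\le n$;
\item[(S2)] whenever $j-i\ge2$ and $(i,j)\ne(0,n+1)$, some $v_m$ with $i<m<j$ lies outside the closed parallelogram with vertices $\pm v_i,\pm v_j$.
\end{enumerate}
\end{defn}

\begin{thm}\label{AF}
Let $v_0,\dots,v_{n+1}$ be a stable chain of primitive vectors of a lattice $\Lambda\subset\R^2$. There is an asymptotically flat Ricci-flat space of positive mass with an isometric action of $\R^2/2\pi\Lambda$, whose isotropy circles along the boundary of the orbit space are generated in order by $v_0,\dots,v_{n+1}$. It is smooth except at the $n+1$ fixed points, where it is asymptotic to flat cones $\mathbb C^2/\Gamma$.
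\end{thm}

The precise asymptotics are given in Lemmas \ref{infty} and \ref{corner}. The harmonic map method behind this theorem is due to Weinstein \cite{W1,W2}, and was applied to toric instantons by Kunduri and Lucietti \cite{KL}. Li and Sun \cite{LS1} removed the cone angles for certain chains by adjusting the rod lengths, and so found smooth asymptotically flat instantons with arbitrary $b_2$. The relation between cone angles and the variation of a renormalized energy appears in the work of Han, Khuri, Weinstein and Xiong \cite{HKWX}. We maximize such an energy, and (S2) is what keeps the maximum away from the boundary.

The main new point is a family of stable chains that wind around the origin arbitrarily often and have $2\chi+3\tau=1$. All their singularities can be filled by Ricci-flat ALE spaces. We close up the ends by a conformal version of the Einstein--Straus construction \cite{ES}, in which positive mass makes $\int\sigma_2$ positive.

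Sections 2 and 3 contain the estimates for harmonic maps, and Section 4 proves Theorem \ref{AF}. The chains are constructed in Section 5 and glued in Section 6. Section 7 identifies the resulting manifolds and proves the other results.

\section{Preliminary estimates}

Let $\HH$ be the space of positive definite quadratic forms of determinant one on $\R^2=\{(\phi,t)\}$. Writing
\[ \Phi=X^{-1}(dt+\omega\,d\phi)^2+X\,d\phi^2 , \]
we give $\HH$ the hyperbolic metric $X^{-2}(dX^2+d\omega^2)$, with distance $d$. Unimodular changes of coordinates act by isometries. For $v=(a,c)\neq0$, the function $b_v(\Phi)=\ln\Phi(v,v)$ is a Busemann function of the boundary point $\omega_v=-c/a$. Thus $|\nabla b_v|=1$ and $0\le\nabla^2b_v\le1$.

Let $\Pi=\{(\rho,z):\rho>0\}$. We regard maps on $\Pi$ as axisymmetric maps on $\R^3$ minus the $z$-axis, and $\Delta$ and $\operatorname{div}$ refer to $\R^3$. In an orthonormal frame, the tension of $\Phi:\Pi\to\HH$ is
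\begin{equation}\label{tension}
\mathcal T(\Phi)=\Big(\Delta\ln X+X^{-2}|\nabla\omega|^2,\ X\operatorname{div}(X^{-2}\nabla\omega)\Big).
\end{equation}
We use three standard facts about maps into $\HH$. The Dirichlet problem for harmonic maps is solvable on smooth bounded domains \cite{Ham}. Harmonic maps with bounded image satisfy interior estimates \cite{Cheng}. Finally, in the weak sense \cite{W2},
\begin{equation}\label{sub}
\Delta\,d(\Phi,\Psi)\ge-|\mathcal T(\Phi)|-|\mathcal T(\Psi)| .
\end{equation}

There are two elementary kinds of harmonic maps. A \emph{$v$-ray} is a map $c(\ln\rho)$, where $c$ is a unit speed geodesic with $c(-\infty)=\omega_v$. An example is the $(1,0)$-ray $\Phi_\infty=\rho\,d\phi^2+\rho^{-1}dt^2$. A \emph{flat corner} at $z_*$ from $v$ to $v'$ is a map
\begin{equation}\label{flatcorner}
c\Big(s_0+\operatorname{arcsinh}\frac{z-z_*}\rho\Big),\qquad c(-\infty)=\omega_v,\quad c(+\infty)=\omega_{v'},\quad s_0\in\R .
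\end{equation}

A \emph{rod structure} is a piecewise constant function $v(z)\in\R^2\setminus\{0\}$. The finitely many points where the line $\R v(z)$ jumps are its \emph{corners}, and the intervals between them are its \emph{rods}. A map is \emph{tame} if it is at bounded distance from a $v(z)$-ray near each point of a rod, and its distance from a fixed point of $\HH$ is $O(\ln\frac1\rho)$ as $\rho\to0$, locally uniformly in $z$.

\begin{lemma}\label{compare}
Let $\Phi,\Phi'$ be tame harmonic maps whose rod structures span the same lines outside a finite union $\Sigma$ of bounded intervals of the axis. Then
\[ d(\Phi,\Phi')(x)\le\limsup_{|y|\to\infty}d(\Phi,\Phi')(y)+\int_\Sigma\frac{dz'}{|x-z'|}. \]
\end{lemma}

\begin{proof}
Let $f$ be $d(\Phi,\Phi')$ minus the integral. It is subharmonic off the axis. Near an interior point of $\Sigma$ the integral is $2\ln\frac1\rho+O(1)$. So $f$ is bounded above near all but finitely many points of the axis, and extends subharmonically there because the axis is polar. Near an exceptional point $x_0$ we have $f\le C\ln\frac1\rho$. The mean value inequality on $B(x,\frac12|x-x_0|)$ improves this to $f(x)\le C\ln\frac1{|x-x_0|}$, so $x_0$ is removable too. The maximum principle finishes the proof.
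\end{proof}

Fix a chain satisfying (S1). For $L\in[0,\infty)^n$ put $z_0=0$ and $z_m=L_1+\dots+L_m$. Let $v_L(z)=v_m$ on $(z_{m-1},z_m)$, and $v_L(z)=v_0$ outside $[z_0,z_n]$. If $L\ne0$, the corners are the distinct points among the $z_j$. Let $r_j=|x-z_j|$ and $r=\min_jr_j$. Define
\begin{equation}\label{energy}
q_L(\Psi)^2=\big|\Psi_\rho-\rho^{-1}\nabla b_{v_L(z)}\big|^2+|\Psi_z|^2,\qquad
E_L(\Psi)=\frac14\int_\Pi\rho\,q_L(\Psi)^2\,d\rho\,dz .
\end{equation}

\begin{lemma}\label{model}
There is a tame map $\Psi_L$ with rod structure $v_L$, at bounded distance from a flat corner near each corner, such that
\[ |\mathcal T(\Psi_L)|\le C_L(1+|x|)^{-4},\qquad d(\Psi_L,\Phi_\infty)=O(|x|^{-1})\ \text{at infinity},\qquad E_L(\Psi_L)\le C . \]
The last constant does not depend on $L$.
\end{lemma}

\begin{proof}
Take $\Psi_0=\Phi_\infty$. For $L\ne0$, let $e_j$ be the jump of $\omega_{v_L(z)}$ at the corner $z_j$, so that $\sum e_j=0$. Summing over distinct corners, set
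\begin{equation}\label{ansatz}
V=1+\sum\frac{|e_j|}{2r_j},\qquad V'=\sum\frac{e_j}{2r_j},\qquad X=\rho V,\qquad\omega=\sum\frac{e_j(z-z_j)}{2r_j}.
\end{equation}
Then $\omega_\rho=\rho V'_z$ and $\omega_z=-\rho V'_\rho$, and \eqref{tension} becomes
\begin{equation}\label{tmodel}
\mathcal T(\Psi_L)=V^{-2}\big(|\nabla V'|^2-|\nabla V|^2,\ 2(V_zV'_\rho-V_\rho V'_z)\big).
\end{equation}
Near $z_j$ one of $V\pm V'$ is smooth, so the tension is bounded. The behavior at the axis and at infinity is read off from \eqref{ansatz}.

The numbers $|e_j|$ range over a finite set of positive values. So, uniformly in $L$,
\[ V\ge1+c/r,\qquad|\nabla V|+|\nabla V'|\le C/r^2,\qquad|\omega-\omega_{v_L(z)}|\le C\rho^2/r^2 . \]
The angle between $\nabla b_v$ and $X\partial_X$ is at most $2|\omega-\omega_v|/X$. Hence $q_L(\Psi_L)\le C/(r(1+r))$, and $E_L(\Psi_L)\le C\int_0^\infty(1+r)^{-2}dr$.
\end{proof}

\begin{prop}\label{exist}
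There is a unique tame harmonic map $\Phi_L$ with rod structure $v_L$ and $d(\Phi_L,\Phi_\infty)\to0$ at infinity. It depends continuously on $L\in[0,\infty)^n$ in $C^\infty_{\rm loc}(\Pi)$, and
\begin{equation}\label{grad}
d(\Phi_L,\Psi_L)\le\frac{C_L}{1+|x|},\qquad|\nabla\Phi_L|\le\frac{2n+3}\rho .
\end{equation}
\end{prop}

\begin{proof}
Solve the Dirichlet problem with boundary values $\Psi_L$ on axisymmetric domains exhausting the complement of the axis. By \eqref{sub}, the distance from each solution to $\Psi_L$ is at most the Newtonian potential of $|\mathcal T(\Psi_L)|$, which is $O((1+|x|)^{-1})$. A subsequence converges to $\Phi_L$. Uniqueness and continuity follow from Lemma \ref{compare} and interior estimates.

Apply Lemma \ref{compare} to $\Phi_L$ and a small translate of it in $z$. This gives $|\partial_z\Phi_L|\le\sum1/r_j\le(n+1)/\rho$. Next apply it to $\Phi_L$ and its dilation by a factor $\lambda$ about the point $(0,z)$. The distance at infinity is $|\ln\lambda|$, so letting $\lambda\to1$ gives $\rho|\partial_\rho\Phi_L|\le1+\sum|z-z_j|/r_j\le n+2$ at $(\rho,z)$.
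\end{proof}

\section{Estimates at the axis and at infinity}

Near a rod with vector $v$, choose unimodular coordinates $(\phi',t')$ with $\partial_{\phi'}$ parallel to $v$, and write
\begin{equation}\label{UY}
\Phi=\rho e^{2U}(d\phi'+Y\,dt')^2+\rho^{-1}e^{-2U}dt'^2 .
\end{equation}
Then $q^2=4|\nabla U|^2+\rho^2e^{4U}|\nabla Y|^2$, and the harmonic map equations are
\begin{equation}\label{UYeq}
2\Delta U=\rho^2e^{4U}|\nabla Y|^2,\qquad\operatorname{div}(\rho^2e^{4U}\nabla Y)=0 .
\end{equation}
The second equation says that $\operatorname{div}(e^{4U}\nabla Y)=0$ on $\R^5$, with $\rho$ the radius in $\R^4$.

\begin{lemma}\label{axis}
Let $\Phi$ be a tame harmonic map with $|\nabla\Phi|\le C_0/\rho$ and no corner in $(-2,2)$. Choose the coordinates in \eqref{UY} so that $U=Y=0$ at $(\rho,z)=(1,0)$. Then $U$ and $Y$ are smooth functions of $(\rho^2,z)$ on the unit ball, and each derivative is bounded in terms of $C_0$.
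\end{lemma}

\begin{proof}
The distance from $\Phi$ to the ray $U=Y=0$ is subharmonic on $B_2$ by tameness. By the gradient bound it is at most $C+C\ln\frac2\rho$. So it is at most $C$ on $B_{3/2}$, by the mean value inequality. Thus $|U|+\rho|Y|+\rho|\nabla U|\le C$ there.

As $U$ is bounded and subharmonic, \eqref{UYeq} bounds $\int\rho^2|\nabla Y|^2$ on a smaller ball. The axis has zero capacity in $\R^5$, so $Y$ is an $H^1$ weak solution there, and $Y\in C^\alpha$ by De Giorgi's theorem. Interior estimates at scale $\rho$ give $|\nabla Y|\le C\rho^{\alpha-1}$. Hence $\Delta U$ is bounded and $U\in C^{1,\alpha}$. Schauder estimates, applied alternately in $\R^5$ and in $\R^3$, give the rest.
\end{proof}

\begin{lemma}\label{infty}
Write $\Phi_L$ as in \eqref{UY} with $(\phi',t')=(\phi,t)$. For some constant $\mass$,
\[ U=\mass|x|^{-1}+O(|x|^{-2}),\qquad Y=O(|x|^{-3}), \]
with the corresponding decay of all derivatives. Moreover, uniformly for bounded $L$,
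\begin{equation}\label{qbound}
q_L(\Phi_L)\le\frac C{r(1+r)} .
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{compare} gives $|U|+\rho|Y|\le C/|x|$ for large $|x|$. So $Y$ is $O(|x|^{-2})$ in $L^2$ average on the balls $B(x,\frac12|x|)\subset\R^5$. By \eqref{UYeq} and the rescaled Lemma \ref{axis}, $Y=O(|x|^{-2})$ with derivatives. Then $\Delta U=O(|x|^{-4})$ and $\nabla U=O(|x|^{-2})$. Now $|x|^{-3}-|x|^{-7/2}$ is a supersolution of the equation for $Y$ near infinity, so $Y=O(|x|^{-3})$. Finally $\Delta U=O(|x|^{-6})$ gives the expansion of $U$.

The bound $q_L\le C/r$ follows from \eqref{grad} where $\rho\ge r/10$, and from the rescaled Lemma \ref{axis} elsewhere. For large $r$, \eqref{qbound} follows from the expansions. Over the finite rods we also use $|\nabla b_{v_m}-\nabla b_{v_0}|=O(1/\rho)$ at $\Phi_L$.
\end{proof}

For a harmonic map $\Phi$, the equations
\begin{equation}\label{nu}
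\nu_\rho=\frac\rho4\big(|\Phi_\rho|^2-|\Phi_z|^2\big)-\frac1{4\rho},\qquad\nu_z=\frac\rho2\langle\Phi_\rho,\Phi_z\rangle
\end{equation}
determine $\nu$ up to a constant, and
\begin{equation}\label{metric}
g=e^{2\nu}(d\rho^2+dz^2)+\rho\,\Phi
\end{equation}
is Ricci-flat on $\Pi\times\R^2$; see \cite{KL}. In the coordinates \eqref{UY}, the function $\gamma=\nu-U$ satisfies
\[ \gamma_\rho=\rho(U_\rho^2-U_z^2)+\tfrac14\rho^3e^{4U}(Y_\rho^2-Y_z^2),\qquad\gamma_z=2\rho U_\rho U_z+\tfrac12\rho^3e^{4U}Y_\rho Y_z . \]
So $\gamma$ is smooth in $(\rho^2,z)$ and constant along the rod. Therefore
\[ \theta(v)=\lim_{\rho\to0}\frac{|v|_g}{\rho\,e^\nu} \]
is constant along the rod. If $\partial_{\phi'}=v$, then $\theta(v)=e^{-\gamma}$. Thus, if $v$ is primitive in $\Lambda$ and $\theta(v)=1$, the metric on $\Pi\times\R^2/2\pi\Lambda$ extends smoothly over the rod when the circle generated by $v$ is collapsed.

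For $\Phi_L$ we normalize $\nu\to0$ at infinity. Then $\gamma=O(|x|^{-2})$, and $\theta=1$ on both unbounded rods. If $L_m>0$ we write $\theta_m(L)=\theta(v_m)$. Integrate the $\rho$-derivative of $\frac12b_{v_m}(\Phi_L)-\frac12\ln\rho-\nu$, using \eqref{nu}. For every $z\in(z_{m-1},z_m)$ this gives
\begin{equation}\label{ham}
\ln\theta_m=\ln|a_m|+\frac14\int_0^\infty\rho\Big(\big|\partial_\rho\Phi_L-\rho^{-1}\nabla b_{v_m}\big|^2-|\partial_z\Phi_L|^2\Big)d\rho .
\end{equation}

\begin{lemma}\label{mass}
If $L\ne0$, then $\mass>0$.
\end{lemma}

\begin{proof}
From \eqref{nu} and the harmonic map equation,
\[ \partial_\rho(\rho\nu_\rho)+\partial_z(\rho\nu_z)=-\tfrac12\rho|\partial_z\Phi_L|^2 . \]
Integrate over $\{\rho>\epsilon,\ |x|<R\}$. Since $|\rho\nu_\rho|\le C\rho\,q_L$, the term on $\rho=\epsilon$ is $O(\epsilon\ln\frac1\epsilon)$. The term on $|x|=R$ tends to $-2\mass$. So $\mass=\frac14\int_\Pi\rho|\partial_z\Phi_L|^2>0$.
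\end{proof}

Changing $s_0$ in \eqref{flatcorner} multiplies $\theta(v)/\theta(v')$ by an exponential, so this ratio determines the flat corner. If $\theta(v)=\theta(v')=1$ and $v,v'$ are primitive, then \eqref{metric} is the flat cone $\mathbb C^2/\Gamma$ with $\Gamma=\Lambda/(\Z v+\Z v')$.

\begin{lemma}\label{corner}
Let $z_*$ be a corner of $v_L$. As $\delta\to0$, the maps $\Phi_L(z_*+\delta x)$ converge to the flat corner with the same ratio $\theta(v)/\theta(v')$. The functions $U,Y$ converge smoothly up to the two rods. In particular, if $\theta(v)=\theta(v')=1$ and $v,v'$ are primitive, then the rescalings of $g$ converge smoothly on compact subsets of $(\mathbb C^2\setminus\{0\})/\Gamma$ to the flat metric.
\end{lemma}

\begin{proof}
By \eqref{grad} and Lemma \ref{axis}, subsequences converge in the stated sense to a harmonic map $\Phi_*$. The distance from $\Phi_L$ to any flat corner from $v$ to $v'$ is bounded and subharmonic near $z_*$. The rescalings of such a function converge in $L^1_{\rm loc}$ to a constant. So $\Phi_*$ has constant distance from each of these flat corners.

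Let $(s,y)$ be Fermi coordinates of $\Phi_*$ along the geodesic $c$. Then $\cosh y\,\cosh(s-s_0-\operatorname{arcsinh}(z/\rho))$ is constant for every $s_0$. Hence $y$ and $s-\operatorname{arcsinh}(z/\rho)$ are constant. The equation $\Delta y=\sinh y\cosh y\,|\nabla s|^2$ forces $y=0$, so $\Phi_*$ is a flat corner. The ratio $\theta(v)/\theta(v')$ is computed by integrating \eqref{nu} along a path between the rods. It therefore passes to the limit and determines $\Phi_*$.
\end{proof}

\section{Removal of the cone angles}

We shall maximize
\[ I(L)=E_L(\Phi_L)+\sum_{m=1}^nL_m\ln|a_m|,\qquad L\in[0,\infty)^n . \]

\begin{lemma}\label{minim}
If $\Psi$ is locally Lipschitz on $\Pi$ and $d(\Psi,\Phi_L)\le C/(1+|x|)$, then $E_L(\Psi)\ge E_L(\Phi_L)$.
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_L$, $b=b_{v_L(z)}$ and $\Xi=\exp_\Phi^{-1}\Psi$. We have
\[ \rho\,q_L(\Psi)^2=\rho|\nabla\Psi|^2-2\partial_\rho\big(b(\Psi)\big)+\rho^{-1}. \]
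Nonpositive curvature gives $|\nabla\Psi|^2\ge|\nabla\Phi|^2+2\langle\nabla\Phi,\nabla\Xi\rangle$. Also $0\le b(\Psi)-b(\Phi)-\langle\nabla b,\Xi\rangle\le\frac12|\Xi|^2$. Integrating by parts on $Q=(\epsilon,R)\times(-R,R)$, we obtain
\[ \int_Q\rho\big(q_L(\Psi)^2-q_L(\Phi)^2\big)\ge-2\int_{\partial Q}\rho\,q_L(\Phi)\,|\Xi|-\int_{\partial Q\cap\{\rho=R\}}|\Xi|^2 . \]
By \eqref{qbound}, the right side is $O(\epsilon\ln\frac1\epsilon)+O(1/R)$.
\end{proof}

\begin{lemma}\label{deriv}
The function $I$ is continuous on $[0,\infty)^n$ and tends to $-\infty$ as $|L|\to\infty$. On each open face of the orthant it is $C^1$, with $\partial I/\partial L_m=\ln\theta_m$ whenever $L_m>0$.
\end{lemma}

\begin{proof}
Continuity of $I$, and of $\theta_m$ where $L_m>0$, follows from Proposition \ref{exist}, \eqref{qbound}, \eqref{ham} and dominated convergence. Lemmas \ref{model} and \ref{minim} give $I(L)\le C+\sum L_m\ln|a_m|$, which tends to $-\infty$ by (S1).

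Let $L'$ differ from $L$ only in $L'_m=\lambda L_m>0$. Let $P$ and $K$ be the contributions to $E_L(\Phi_L)$ of the two terms of $q_L^2$ over the strip $z_{m-1}<z<z_m$. By \eqref{ham}, $P-K=L_m(\ln\theta_m-\ln|a_m|)$. Stretch this strip by $\lambda$ in the $z$ direction and translate the part above it. A stretched flat corner stays at bounded distance from a flat corner, so Lemma \ref{minim} applies to the resulting map. Its energy is $E_L(\Phi_L)+(\lambda-1)P+(\lambda^{-1}-1)K$. Hence
\[ I(L')\le I(L)+(L'_m-L_m)\ln\theta_m(L)+K(\lambda-1)^2/\lambda . \]
Exchange $L$ and $L'$, and use the continuity of $\theta_m$.
\end{proof}

\begin{lemma}\label{open}
Suppose that the rods $i$ and $j$ of $v_L$ meet at a corner $z_*$ and $\theta(v_i)=\theta(v_j)$. Let $i<m<j$ and $v_m=\alpha v_i+\beta v_j$. Define $L(\delta)$ by assigning the vector $v_m$ to the interval $(z_*,z_*+\delta)$. Then for $\Phi_{L(\delta)}$,
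\[ \theta(v_m)/\theta(v_j)\to|\alpha|+|\beta|\quad\text{as }\delta\to0 . \]
\end{lemma}

\begin{proof}
If $v_m$ is parallel to $v_j$ or $v_i$ there is nothing to consider, since (S1) excludes this. Changing signs, assume $\alpha,\beta>0$. Let $\Phi^0$ be the flat corner given by Lemma \ref{corner}. By Lemma \ref{compare}, \eqref{grad} and Lemma \ref{axis}, a subsequence of the maps $\Phi_{L(\delta)}(z_*+\delta x)$ converges, smoothly up to the open rods, to a tame harmonic map $\Phi_*$. It has rods $v_i,v_m,v_j$ and corners $0,1$, and
\[ d(\Phi_*,\Phi^0)\le\int_0^1\frac{dz'}{|x-z'|}. \]

Choose unimodular coordinates in which $v_i$ and $v_j$ have the same first component. Then $\omega_{v_m}$ lies between $\omega_{v_i}$ and $\omega_{v_j}$, so the two jumps $e_j$ have the same sign. Use \eqref{ansatz} without the constant $1$ in $V$, and add a constant to $\omega$ to match the rods. By \eqref{tmodel} this map is harmonic; it is the two-center Gibbons--Hawking solution. Equations \eqref{nu} are solved by $e^{2\nu}=V$, so $\theta(v)$ is the absolute value of the first component of $v$ on each rod. In particular $\theta(v_i)=\theta(v_j)$, so the distance from this map to $\Phi^0$ tends to zero at infinity. By Lemma \ref{compare} it equals $\Phi_*$. Its ratio $\theta(v_m)/\theta(v_j)$ is $\alpha+\beta$.
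\end{proof}

\noindent{\bf Proof of Theorem \ref{AF}.}
By Lemma \ref{deriv}, $I$ attains its maximum at some $L$, and $\theta_m=1$ whenever $L_m>0$.

We first show that $L\ne0$. Consider $L'=(\delta,0,\dots,0)$. Lemma \ref{compare} gives $d(\Phi_{L'},\Phi_\infty)\le1$ for $\rho\ge\delta$. Since $c_1\ne0$,
\[ \int_\delta^1\big(\partial_\rho b_{v_1}(\Phi_{L'})-\rho^{-1}\big)d\rho=-2\ln\tfrac1\delta+O(1). \]
The Cauchy--Schwarz inequality on the strip $0<z<\delta$ yields $E_{L'}(\Phi_{L'})\ge\delta(\ln\frac1\delta-C)$. So $I(L')>0=I(0)$ for small $\delta$.

Now suppose that some $L_m$ vanishes. Then two rods $i$ and $j$ with $j-i\ge2$ and $(i,j)\ne(0,n+1)$ meet at a corner. By (S2), there is $m$ between them with $v_m=\alpha v_i+\beta v_j$ and $|\alpha|+|\beta|>1$. Lemmas \ref{deriv} and \ref{open} give
\[ \frac d{d\delta}I(L(\delta))=\ln\frac{\theta(v_m)}{\theta(v_j)}\longrightarrow\ln(|\alpha|+|\beta|)>0 . \]
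This also holds for $j=n+1$, where $\theta(v_j)=1$. As $I$ is continuous, this contradicts maximality.

So every rod is present and has $\theta=1$. The metric \eqref{metric} has the stated properties by Lemmas \ref{infty}, \ref{mass} and \ref{corner}. \qed

\section{Construction of stable chains}

Fix a primitive vector $v_0\in\Lambda=\Z^2$ and an injective homomorphism $a:\Lambda\to\R$ with $a(v_0)=1$. We embed $\Lambda$ in $\R^2$ by $v\mapsto(a(v),\det(v_0,v))$. This preserves determinants and sends $v_0$ to $(1,0)$.

\begin{defn}
A \emph{T-chain} is a stable chain of primitive vectors of $\Lambda$ such that
\begin{equation}\label{T}
v_m-v_{m-1}=d_mp_mw_m,\qquad p_m=\det(v_{m-1},w_m)>0\qquad(1\le m\le n+1),
\end{equation}
with $w_m\in\Lambda$ primitive and $d_m$ a positive integer. We call $p_m$ the \emph{height} of the corner. The vectors turn counterclockwise through a total angle $h\pi$, and we set
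\[ \kappa=6h-\sum d_m . \]
\end{defn}

For a corner as in \eqref{T}, the cone $\mathbb C^2/\Gamma$ is the cyclic singularity $\frac1{dp^2}(1,dpb-1)$ with $\gcd(b,p)=1$, which is of class T \cite{KSB}. Its Milnor fiber $B$ carries a complete Ricci-flat ALE metric asymptotic to this cone \cite{Su,Wr}. It is a free $\Z_p$ quotient of a Gibbons--Hawking space, and $B=\mathbb C^2$ if $d=p=1$. It has Euler characteristic $d$ and negative definite intersection form. Its fundamental group $\Z_p$ is generated by loops at infinity.

\begin{lemma}\label{short}
For every $(v_0,a)$ and every $\kappa\in\{1,2,3,4\}$ there is a T-chain with $h=1$ and this value of $\kappa$. It has a corner of height one.
\end{lemma}

\begin{proof}
Choose $u\in\Lambda$ with $\det(v_0,u)=1$ and $0<a(u)<1$. Note that $a(u)$ is irrational.

The chains $(v_0,u,-v_0)$ and $(v_0,u-v_0,-v_0)$ have $\kappa=4$. The chain $(v_0,u,u-v_0,-v_0)$ has $\kappa=3$. It satisfies (S2), because each inner vector is the sum of its neighbors.

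For $D\in\{2,4\}$, take the odd integer $b$ with $|Da(u)+b|<1$, and the chain $(v_0,Du+bv_0,-v_0)$. Its edges have lattice lengths $\gcd(D,b\mp1)$. If $D=2$, both corners have $(p,d)=(1,2)$, so $\kappa=2$. If $D=4$, they have $(p,d)=(1,4)$ and $(2,1)$ in some order, so $\kappa=1$.
\end{proof}

We call these chains \emph{short}. They are the rod structures of the Kerr instanton, its quotients, and the Chen--Teo instanton \cite{CT}. The next chains are needed when $l>4k+3$.

\begin{lemma}\label{long}
For every $k\ge1$ there are $(v_0,a)$ and a T-chain with $h=k+1$ and $\kappa=1$. It has a corner of height one.
\end{lemma}

\begin{proof}
Let $N=2k+2$. Let $(p_j)_{j\in\Z}$ be the $N$-periodic sequence with period
\begin{equation}\label{heights}
\underbrace{5k-3,\ \dots,\ 12,\ 7,\ 2}_{k},\ \ 1,\ \ \underbrace{3,\ 8,\ 13,\ \dots,\ 5k-2}_{k},\ \ 5,
\end{equation}
indexed so that $p_1$ is the largest term. The $N$ terms are distinct, and neighbors are coprime. Moreover $d_j=(p_{j-1}+p_{j+1})/p_j$ is an integer.

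For $k=1$ the values of $d_j$ are $3,5,2,1$. For $k\ge2$ they are $4,5,3$ at $p=2,1,3$, and $1$ at $p=5k-3$ and $5k-2$, and $2k-1$ at $p=5$, and $2$ otherwise. In all cases their sum is $6k+5$.

Let $f_j$ be the rotation of the first basis vector of $\Z^2$ by $j\pi/2$, and put
\[ v_j=p_jf_j+p_{j+1}f_{j+1},\qquad0\le j\le N . \]
These vectors are primitive, $v_N=\pm v_0$, and $v_j-v_{j-1}=d_jp_jf_{j+1}$. So \eqref{T} holds with $h=k+1$ and $\kappa=1$.

{\bf Condition (S1).} The line through $v_j$ determines the set $\{p_j,p_{j+1}\}$, so $v_0,\dots,v_{N-1}$ are pairwise independent. We have $\langle v_0,f_1\rangle=\langle v_1,f_1\rangle=p_1$, and $|\langle v_m,f_1\rangle|<p_1$ for $2\le m<N$. Also $\langle v_1,f_0\rangle<0<\langle v_0,f_0\rangle$. So we may take
\[ a(v)=\langle v,f_1+\epsilon f_0\rangle/(p_1+\epsilon p_0) \]
with $\epsilon>0$ small and irrational.

For (S2), let $2\le j-i<N$, and suppose that both $v_{i+1}$ and $v_{j-1}$ lie in the parallelogram $\mathcal P$ with vertices $\pm v_i,\pm v_j$.

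{\bf The case when $j-i$ is odd.} Here $f_j=\pm f_{i+1}$ and $p_{i+1}\ne p_j$. The function $|\langle\cdot,f_j\rangle|$ equals $p_{i+1}$ at $v_i$ and $v_{i+1}$, and equals $p_j$ at $v_{j-1}$ and $v_j$. If $p_{i+1}>p_j$, its maximum on $\mathcal P$ is attained only at $\pm v_i$, so $v_{i+1}\notin\mathcal P$. If $p_{i+1}<p_j$, then likewise $v_{j-1}\notin\mathcal P$. Both are contradictions.

{\bf The case when $j-i$ is even.} In the basis $f_i,f_{i+1}$ we have, up to sign,
\[ v_i=(p_i,p_{i+1}),\quad v_{i+1}=(-p_{i+2},p_{i+1}),\quad v_j=(p_j,p_{j+1}),\quad v_{j-1}=(p_j,-p_{j-1}). \]
Put $F=p_i+p_j$, $G=p_{i+1}+p_{j+1}$ and $\lambda(x,y)=Fy-Gx$. Then $\lambda(v_j)=-\lambda(v_i)$, so $|\lambda|\le|\lambda(v_i)|$ on $\mathcal P$. Clearly $\lambda(v_{i+1})>\lambda(v_i)$ and $\lambda(v_{j-1})<\lambda(v_j)$. So we must have $\lambda(v_{i+1})\le-\lambda(v_i)$ and $\lambda(v_{j-1})\ge-\lambda(v_j)$. With $t_m=(p_{m+1}-p_{m-1})/p_m$, these inequalities say
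\begin{equation}\label{tt}
-t_{i+1}\ge2F/G,\qquad t_j\ge2G/F,\qquad\text{hence}\qquad-t_{i+1}t_j\ge4 .
\end{equation}

For $k=1$ the values of $t_m$ are $-2,1,\frac43,-\frac15$, so \eqref{tt} fails. For $k\ge2$, we have $t=-3$ at $p=2$ and $t=\frac73$ at $p=3$. All other values lie in $[-\frac{10}7,\frac54]$: they are $1$, $-\frac15$, $-10/p$ with $p\ge7$, $10/p$ with $p\ge8$, and two numbers of modulus less than one. Since $3\cdot\frac54<4$ and $\frac{10}7\cdot\frac73<4$, \eqref{tt} forces $p_{i+1}=2$ and $p_j=3$. Then $j-i=3$, which is odd. This is again a contradiction.
\end{proof}

\section{Gluing}

Take finitely many T-chains for the same $(v_0,a)$. Concatenate them into a cycle, changing the sign of a whole chain where needed. Label the sides of a polygon by this cycle, multiply by the torus $\R^2/2\pi\Lambda$, and collapse over each side the circle given by its label. Replacing the cone at each corner by its Milnor fiber gives a closed manifold $M$. We orient $M$ by the complex orientation of the cones. This is consistent because $\det(v_{m-1},v_m)>0$ at every corner.

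\begin{prop}\label{glue}
$M$ carries metrics satisfying \eqref{classA} with $\int_M|\Ric|^2$ arbitrarily small.
\end{prop}

\begin{proof}
Let $g_i$ be the Ricci-flat metrics given by Theorem \ref{AF}. Each end is the quotient of $\{|x|>C\}\times\R$ by the same screw motion, which translates $t$ by $2\pi$ and rotates $\phi$ by $2\pi a(u)$. All constructions on the ends below commute with this motion. We omit the index $i$ when working on one end.

Put $\mu_0=2\mass$, which is positive by Lemma \ref{mass}. For a function $\mu(s)$, let
\[ \hat g_\mu=dt^2+\frac{ds^2}{1-2\mu(s)/s}+s^2g_{S^2}. \]
With $s=|x|(1+\mu_0/2|x|)^2$, Lemma \ref{infty} gives
\begin{equation}\label{optical}
e^{2U}g=dt^2+\big(1+4\mass/|x|\big)|dx|^2+O(s^{-2})=\hat g_{\mu_0}+O(s^{-2}),
\end{equation}
with the corresponding decay of derivatives.

For a product $dt^2+\bar g$ the Euler form vanishes, so $|W|^2=-4\sigma_2$ is half the squared norm of the trace-free Ricci tensor of $\bar g$. The radial and tangential Ricci eigenvalues of $\hat g_\mu$ differ by $(\mu'-3\mu/s)/s^2$. Hence
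\begin{equation}\label{weyl}
|W(\hat g_\mu)|^2=\tfrac13s^{-4}(\mu'-3\mu/s)^2 .
\end{equation}

{\bf Step 1: closing up the ends.} Fix a smooth function $0\le\zeta\le1$ equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$. For large $s_0$ set
\[ \mu(s)=\mu_0\Big(\frac s{s_0}\Big)^3\Big(1-3\int_1^{s/s_0}\zeta(y)y^{-4}dy\Big). \]
Then $\mu=\mu_0$ for $s\le s_0$, and $\mu'-3\mu/s=-3\mu_0\zeta(s/s_0)/s$. For $s\ge2s_0$ we have $2\mu/s=s^2/R^2$, where
\[ R^2=\frac{s_0^3}{2\eta\mu_0},\qquad\eta=1-3\int_1^2\zeta y^{-4}dy>0 . \]
So there $\hat g_\mu$ is the product of a line with the round sphere $S^3_R$ of radius $R$.

Given a large $R$, this formula determines $s_0\asymp R^{2/3}$ for each end. Define a new metric $g'$ on that end as follows.
\begin{itemize}
\item On $s\le s_0/4$, keep $g$.
\item On $s_0/4\le s\le s_0/2$, pass conformally from $g$ to $e^{2U}g$ by a cutoff.
\item On $s_0/2\le s\le s_0$, interpolate between $e^{2U}g$ and $\hat g_{\mu_0}$.
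\item On $s_0\le s\le3s_0$, use $\hat g_\mu$.
\end{itemize}
Let the screw motion act on $S^3_R\times\R$, rotating about a great circle. Remove disjoint balls $\{s<2s_0\}$ centered at equally spaced points of this circle, one for each chain in cyclic order. Call the quotient of the remainder $\mathcal O$, and attach the modified ends to it. The result is $M$ with its cone points not yet replaced.

The Ricci tensor of $g'$ vanishes on $s\le s_0/4$. It is $O(s_0^{-3})$ on the necks $\mathcal N=\{s_0/4\le s\le2s_0\}$, and $O(R^{-2})$ on $\mathcal O$. Hence $\int|\Ric|^2=O(R^{-1})$.

Apply the Chern--Gauss--Bonnet formula to $(\mathcal N\cup\mathcal O,g')$ and to the original ends $(\{s\ge s_0/4\},g_i)$. All have Euler characteristic zero. The boundary terms at $s=s_0/4$ agree, and those at infinity vanish. Therefore
\[ 4\int\sigma_2(g')=\sum_i\int_{s\ge s_0/4}|W(g_i)|^2-\int_{\mathcal N\cup\mathcal O}|W(g')|^2 . \]
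The Weyl energy is conformally invariant. So \eqref{optical} and \eqref{weyl} give
\begin{equation}\label{gain}
4\int\sigma_2(g')=\sum_i24\pi^2\mu_{0}^2\,s_{0}^{-3}\int_1^\infty(1-\zeta^2)y^{-4}dy+O(R^{-8/3}).
\end{equation}
The main term is of order $R^{-2}$, so the total is positive for large $R$.

On each slice $\{t=\text{const}\}$, the three-dimensional Hardy inequality along rays, from $s=s_0/4$ out to $s\asymp R$, gives
\[ \int_{\mathcal N}f^2\le Cs_0^2\Big(\int|\nabla f|^2+R^{-2}\int_{\mathcal O}f^2\Big). \]
The scalar curvature is $6R^{-2}$ on $\mathcal O$, is $O(s_0^{-3})$ on $\mathcal N$, and vanishes elsewhere. So for large $R$,
\begin{equation}\label{yam}
\int\big(6|\nabla f|^2+Sf^2\big)\ge5\int|\nabla f|^2+5R^{-2}\int_{\mathcal O}f^2 .
\end{equation}
We now fix $R$.

{\bf Step 2: replacing the cone points.} Let $\varrho$ be the radius in the flat cone at a corner. By Lemma \ref{corner}, $g'$ differs from the flat metric by $o(1)$ in the scale-invariant $C^2$ norm on $\{\delta\le\varrho\le2\delta\}$, as $\delta\to0$. The same holds for the ALE metric of the Milnor fiber, once it is scaled down far enough. Interpolate between the two on this annulus, and use the ALE metric inside.

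The new metric on $M$ is Ricci-flat inside, and its curvature on the annulus is $o(\delta^{-2})$. So $\int\sigma_2$ and $\int|\Ric|^2$ change by $o(1)$. The four-dimensional Hardy inequality on the cone, with the Poincar\'e inequality on a fixed compact set, gives
\[ \delta^{-2}\int_{\delta\le\varrho\le2\delta}f^2\le C\Big(\int_M|\nabla f|^2+\int_{\mathcal O}f^2\Big), \]
with $C$ independent of $\delta$. Hence \eqref{yam} holds on $M$ with $4$ in place of $5$ for small $\delta$. So the conformal Laplacian is positive, and $Y>0$.
\end{proof}

\section{Existence}

From now on the chains are those of Lemmas \ref{short} and \ref{long}, with at most one from Lemma \ref{long}. Let $h$ and $\kappa$ denote the sums of their invariants.

\begin{lemma}\label{betti}
$M$ is simply connected, with $b^+=h-1$ and $b^-=5h-1-\kappa$.
\end{lemma}

\begin{proof}
Outside the Milnor fibers, the fundamental group is generated by a principal torus orbit. The fundamental group of each Milnor fiber is generated by its boundary. So $\pi_1(M)$ is generated by the torus. The torus can be pushed into the Milnor fiber of a corner of height one, which is simply connected. Hence $\pi_1(M)=1$.

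The torus acts without fixed points outside the Milnor fibers, so $\chi(M)=\sum d_m=6h-\kappa$.

Replace each Milnor fiber by the toric resolution of its cone. This exchanges negative definite pieces along lens spaces, so it preserves $b^+$. It also preserves $h$. We obtain a smooth toric manifold with $n'$ fixed points and $b_2=n'-2$. Choose a generic $\xi\in\Lambda$, and write $\xi=\alpha v+\beta v'$ at each corner $(v,v')$. The signature is the sum of the signs of $\alpha\beta$ \cite{AH}. This sign is positive at exactly $h$ corners. So the signature is $2h-n'$, and $b^+=h-1$.
\end{proof}

This already determines $M$ up to homeomorphism when $b^+\neq b^-$. The next lemma identifies the smooth structure.

\begin{lemma}\label{smooth}
The Milnor fibers can be attached so that $M$ is diffeomorphic to a connected sum of copies of $S^4$, $S^2\times S^2$, $\CP$ and $\CPb$.
\end{lemma}

\begin{proof}
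Let $T_w(v)=v+\det(v,w)w$. Consider a cyclic word in such twists, together with a primitive vector $v$ that returns to $\pm v$ when the letters are applied in order. Take the Lefschetz torus fibration over a disc with these vanishing cycles, and collapse the circles of class $v$ in the fibers over the boundary. This gives a closed manifold. The \emph{height} of a letter $T_w$ is $|\det(v',w)|$, where $v'$ is the vector on which it acts. We use three standard facts \cite{Sy,Ev}.
\begin{itemize}
\item Hurwitz moves do not change the manifold.
\item A block of $d$ equal letters of height $p\ge1$ is a corner \eqref{T} filled with its Milnor fiber. In particular, a letter of height one is a smooth toric corner.
\item A letter of height zero is a connected sum with $\CPb$.
\end{itemize}
Every diffeomorphism of a lens space is isotopic to an isometry \cite{Bo}. So the isometric gluings in Proposition \ref{glue} can be chosen to make $M$ the manifold of the word $\prod T_{w_m}^{d_m}$. By the theorem of Orlik and Raymond \cite{OR} on smooth toric manifolds, it suffices to reduce all heights to at most one by Hurwitz moves.

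Among the short chains, only the one with $\kappa=1$ needs attention. In a suitable basis its word is $x^4y$, or the reverse, with $x=T_{(1,0)}$, $y=T_{(0,1)}$ and initial vector $(2,1)$. Move $y$ past two letters $x$, conjugating these. The heights become $1,1,0,1,1$.

Now suppose that a long chain is present. Move the short chains along it, conjugating them, until they sit between its corners of heights $2$ and $1$. They remain short chains of the same types. Read from this point, the long chain is an alternating word in powers of $x$ and $y$. Its heights are $1,3,8,\dots,7,2$, and its initial vector is $(2,1)$ in a suitable basis.

The relation $xyx=yxy$ is realized by Hurwitz moves. Let $\Theta=xyx$. For any word $Z$ in $x$ and $y$,
\[ x^{d+1}\,y\,x^{d'+1}Z\ \sim\ x^dy^{d'}\overline Z\,\Theta , \]
where the bar exchanges $x$ and $y$. This move deletes a height equal to the sum of its two neighbors. In \eqref{heights} the largest height has this property, and this remains true after each deletion until only $1,2$ are left. So the long chain is equivalent to $x^4y\,\Theta^{2k}$.

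We have already treated $x^4y$. The word $\Theta^2$ has central product and its letters generate $SL_2(\Z)$, so it is Hurwitz equivalent to each of its conjugates. We may therefore rewrite each $\Theta^2$ in a basis where $x$ is the twist along the current vector. Then $\Theta^2\sim xxyxxy$, whose heights are $0,0,1,1,1,1$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Necessity of \eqref{HT} follows from \eqref{GB}. For sufficiency, reverse the orientation if needed so that $k\le l\le5k+3$. Put $h=k+1$ and $\kappa=5k+4-l$, so that $1\le\kappa\le4h$.

If $\kappa\ge h$, choose $h$ short chains whose values of $\kappa$ add up to the given one. If $\kappa<h$, choose the chain of Lemma \ref{long} with $h-\kappa+1$ half-turns. Add $\kappa-1$ short chains with $\kappa=1$ for the same $(v_0,a)$. By Proposition \ref{glue} and \cite{CGY1}, the resulting manifold $M$ carries an admissible metric. By Lemma \ref{betti}, $b^+=k$ and $b^-=l$.

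If $l>k$, the connected sum in Lemma \ref{smooth} contains $\CPb$. Since $(S^2\times S^2)\#\CPb\cong\CP\#2\CPb$, it is $k\CP\#l\CPb$.

If $l=k$, all chains have $\kappa=4$, and $M$ is toric. If we use $(v_0,u,-v_0)$ throughout, then all invariant spheres have self-intersection zero and $M\cong\#_k(S^2\times S^2)$. If $k\ge1$ and we replace one chain by $(v_0,u-v_0,-v_0)$, then some invariant sphere has self-intersection $\pm1$ and $M\cong k\CP\#k\CPb$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{homeo}.}
Necessity follows from \eqref{adm} and \eqref{GB}. Conversely, a simply connected closed four-manifold of positive scalar curvature is homeomorphic to some $\#_k(S^2\times S^2)$ or $k\CP\#l\CPb$, by the theorems of Lichnerowicz, Donaldson and Freedman; see \cite[\S2d]{Chang}. For the latter, $2\chi>3|\tau|$ is \eqref{HT}. So Theorem \ref{main} applies. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.}
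By \cite{CGY2}, every conformal class satisfying \eqref{classA} contains an admissible metric of constant $\sigma_2$. This gives (1). Part (2) is contained in Proposition \ref{glue}. For (3), note that $2\chi+3\tau=1$ when $l=5k+3$, and apply \eqref{GB} to an admissible metric. \qed

\end{document}
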